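\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\FB}{\mathbf{B}}
\newcommand{\FC}{\mathbf{C}}
\newcommand{\FL}{\mathbf{L}}
\newcommand{\FM}{\mathbf{M}}
\newcommand{\FN}{\mathbf{N}}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
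\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Stability of the radiation-dominated universe]{Future stability of the radiation-dominated universe for the Einstein-Israel-Stewart system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Einstein equations with zero cosmological constant, coupled to a viscous radiation fluid of Israel-Stewart type. We prove that the spatially flat Friedmann solution on $\R^3$, whose expansion is decelerated, is nonlinearly stable to the future. The perturbations are small in unweighted Sobolev spaces and have no symmetry. The perturbed spacetimes are future causally geodesically complete, the fluid returns to equilibrium, and the rescaled metric perturbation scatters to a free wave. The main obstacle is that the coupling between the fluid and the gravitational field is not integrable in time. It is removed by a time-frequency functional which is equivalent to the natural energy, both inside and outside the Hubble horizon, and which captures the dissipation of the fluid. Along the way, the Israel-Stewart equations with shear stress are shown to be symmetrizable near equilibrium.
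\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

The Einstein-Israel-Stewart system describes a self-gravitating relativistic fluid whose viscous stress has a positive relaxation time \cite{IS}. For radiation, the energy density is three times the pressure and there is no bulk viscosity. With zero cosmological constant and in geometric units, the system reads
\begin{equation}\label{EIS}
\left\{\begin{aligned}
&\Ric_{ab}=T_{ab},\qquad T_{ab}=p\,(4u_au_b+g_{ab})+\pi_{ab},\\
&\na^aT_{ab}=0,\\
&\tau\Big(\lag u^c\na_c\pi\rag+\frac43(\na_cu^c)\pi\Big)+\pi
=-2\eta\sigma+\frac{\ell_1}{p}\lag\pi\pi\rag+\ell_2\tau\lag\pi\sigma\rag+\ell_3\tau\lag\pi\omega\rag .
\end{aligned}\right.
\end{equation}
Here $g$ is a metric of signature $(-,+,+,+)$, $p>0$ is the pressure, and $u$ is the future unit velocity. The shear stress $\pi$ is symmetric, trace-free and orthogonal to $u$. The bracket $\lag\cdot\rag$ projects a two-tensor onto $u^\perp$ and takes the symmetric trace-free part. The shear is $\sigma=\lag\na u\rag$, the vorticity $\omega$ is the skew part of $\na u$ on $u^\perp$, and products of two-tensors are matrix products. The viscosity and the relaxation time are those of a conformal fluid,
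\[
\eta=\eta_0p^{3/4},\qquad \tau=\tau_0p^{-1/4},\qquad \eta_0,\tau_0>0,
\]
and $\ell_1,\ell_2,\ell_3$ are arbitrary real constants; see \cite{BRSSS,DNMR}. At equilibrium the characteristic speeds of the fluid are $0$, $\pm c_T$ and $\pm c_L$, where
\[
c_T^2=\frac{\mu}{4},\qquad c_L^2=\frac{1+\mu}{3},\qquad \mu=\frac{\eta_0}{\tau_0}.
\]
Our only assumption on the coefficients is that these speeds are less than the speed of light:
\begin{equation}\label{causal}
0<\mu<2 .
\end{equation}

Let $m=-dt^2+|dx|^2$. The radiation-dominated Friedmann-Lema\^itre-Robertson-Walker (FLRW) universe is the solution
\begin{equation}\label{FLRW}
g=t^2m,\qquad p=t^{-4},\qquad u=t^{-1}\pa_t,\qquad \pi=0,\qquad (t,x)\in(0,\infty)\times\R^3 .
\end{equation}
Its scale factor grows like the square root of the proper time $t^2/2$, so the expansion is decelerated. We ask whether small perturbations of \eqref{FLRW}, given at an arbitrary time $t_0>0$, produce future complete spacetimes, and whether these approach \eqref{FLRW}. Both questions will be answered in the affirmative.

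Let $(u,e_1,e_2,e_3)$ be the orthonormal frame obtained from $(u,\pa_1,\pa_2,\pa_3)$ by the Gram-Schmidt process. Define the perturbation by
\begin{equation}\label{pert}
g=t^2\bar g,\quad \bar g=m+h,\quad p=t^{-4}(1+q),\quad u_i=tw_i,\quad \pi(e_i,e_j)=t^{-4}s_{ij}.
\end{equation}
Thus $s$ is a symmetric trace-free $3\times3$ matrix. With $\pa=(\pa_t,\na_x)$, put
\[
U=[q,w,s],\qquad H=th,\qquad Y=[h,\pa H,U].
\]
The coordinates are fixed by the wave gauge
\begin{equation}\label{gauge}
\Gamma^a:=\bar g^{bc}\,\Gamma^a_{bc}=\frac2t\,(\bar g^{0a}-m^{0a}),
\end{equation}
where $\Gamma^a_{bc}$ are the Christoffel symbols of $\bar g$.

We first consider the linearized system with sources, which is derived in Section \ref{sec.red}:
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\pa_t^2H-\Delta_x H=t^{-1}(\FM h+\FB U)+F,\\
&\pa_tq+\tfrac43(\na_x\cdot w+\tr K)=f_1,\\
&\pa_tw+\tfrac14(\na_xq+\na_x\cdot s)-\tfrac12\na_xh_{00}=f_2,\\
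&\pa_ts+2\mu\lag\na_xw+K\rag+\tau_0^{-1}s=f_3,\\
&t\,m^{bc}\big(\pa_bh_{ac}-\tfrac12\pa_ah_{bc}\big)-2h_{0a}=r_a .
\end{aligned}\right.
\end{equation}
Here $K_{ij}=\frac12(\pa_th_{ij}-\pa_ih_{0j}-\pa_jh_{0i})$. The constant linear maps $\FM$ and $\FB$ are defined by
\begin{equation}\label{MB}
\begin{gathered}
(\FM h+\FB U)_{00}=6(q-h_{00}),\qquad (\FM h+\FB U)_{0i}=2h_{0i}-8w_i,\\
(\FM h+\FB U)_{ij}=2(q+h_{00})\delta_{ij}+2s_{ij}.
\end{gathered}
\end{equation}
The last line of \eqref{lin} is the linearized gauge condition. Only $s$ has a damping term. We write $f=[f_1,f_2,f_3]$ and
\[
\rho(k)=\frac{|k|^2}{1+|k|^2},\qquad \varpi(t,k)=\frac1{t^2}+\frac{|k|}{(1+|k|t)^2}.
\]

\begin{theorem}\label{thm.tf}
Assume \eqref{causal} and let $t_0>0$. There is a quadratic form $\CE(t,k)$ in $\hat Y(t,k)$, with
\[
\CE(t,k)\sim|\hat Y(t,k)|^2\qquad\text{uniformly in } t\ge t_0,\ k\neq0,
\]
such that every solution of the Fourier transform of \eqref{lin} satisfies
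\begin{equation}\label{tf}
\pa_t\CE+\la\big(|\hat s|^2+\rho|\hat U|^2\big)
\le C\varpi\,\CE+C\big(|\hat F|+t^{-1}|\hat r|\big)\CE^{1/2}+C\rho^{-1}|\hat f|^2 .
\end{equation}
\end{theorem}

\begin{remark}
The direct energy estimate gives $t^{-1}$ in place of $\varpi$, and so it allows polynomial growth. In contrast, $\int_{t_0}^\infty\varpi\,dt\le1+t_0^{-1}$ for every $k$.
\end{remark}

For an integer $n\ge1$, define the energy and the dissipation rate by
\[
E_n(t)=\|Y(t)\|_{H^n}^2,\qquad \CD_n(t)=\|s(t)\|_{H^n}^2+\|\na_xU(t)\|_{H^{n-1}}^2 .
\]

\begin{corollary}\label{cor.lin}
Let $Y\in C([t_0,T];H^n)$ solve \eqref{lin}. Then, with $C$ independent of $T$,
\begin{multline}\label{lin.est}
\int_{\R^3}(1+|k|^2)^n\sup_{t_0\le t\le T}|\hat Y(t,k)|^2\,dk+\int_{t_0}^T\CD_n\,dt\le CE_n(t_0)\\
+C\Big(\int_{t_0}^T\big(\|F\|_{H^n}+t^{-1}\|r\|_{H^n}\big)dt\Big)^2
+C\int_{t_0}^T\big(\|f\|_{H^n}^2+\|f\|_{\dot H^{-1}}^2\big)dt .
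\end{multline}
\end{corollary}

We now turn to the nonlinear problem. An initial data set on $\{t_0\}\times\R^3$ consists of a Riemannian metric $\mathring g$, a second fundamental form $\mathring K$, and the values of the fluid variables. The latter are recorded as $U_0$ through \eqref{pert}. With $\mathbf n$ the future unit normal, the data must satisfy the constraint equations
\begin{equation}\label{constr}
{\rm Scal}(\mathring g)-|\mathring K|^2+(\tr\mathring K)^2=2T(\mathbf n,\mathbf n),\qquad
({\rm div}\,\mathring K-d\tr\mathring K)_i=T(\mathbf n,\pa_i).
\end{equation}
The data of \eqref{FLRW} are $\mathring g=t_0^2\delta$, $\mathring K=\delta$ and $U_0=0$.

\begin{theorem}\label{thm.non}
Assume \eqref{causal}. Let $t_0>0$ and let $N\ge4$ be an integer. There is $\eps_0>0$ with the following property. Suppose that the data satisfy \eqref{constr} and
\[
\eps:=\|t_0^{-2}\mathring g-\delta\|_{H^{N+1}}+\|\mathring K-\delta\|_{H^N}+\|U_0\|_{H^N}\le\eps_0 .
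\]
Then \eqref{EIS}, \eqref{gauge} has a unique solution on $[t_0,\infty)\times\R^3$ with these data, with $h_{0a}(t_0)=0$ and with $Y\in C([t_0,\infty);H^N)$. It satisfies
\begin{equation}\label{non.est}
\sup_{t\ge t_0}E_N(t)+\int_{t_0}^\infty\CD_N\,dt+\Big(\int_{t_0}^\infty\|[h,\pa h]\|_{L^\infty}\,dt\Big)^2\le C\eps^2 .
\end{equation}
The slices $\{t={\rm const}\}$ are Cauchy hypersurfaces, and every causal geodesic is future complete.
\end{theorem}

\begin{theorem}\label{thm.asy}
The solution of Theorem \ref{thm.non} satisfies
\begin{equation}\label{rates}
\|h(t)\|_{L^\infty}+\|\pa h(t)\|_{H^N}\le\frac{C\eps}{t},\qquad
\|U(t)\|_{L^\infty}+\|\na_xU(t)\|_{H^{N-2}}\le\frac{C\eps}{\sqrt t}.
\end{equation}
Moreover, there is a solution $H^+$ of $\pa_t^2H^+=\Delta_xH^+$ with $\|\pa H^+\|_{H^{N-1}}\le C\eps$ such that
\begin{equation}\label{scat}
\lim_{t\to\infty}\Big(\|\pa(H-H^+)(t)\|_{H^{N-1}}+\|[h,U](t)\|_{H^{N-1}}\Big)=0 .
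\end{equation}
\end{theorem}

\begin{remark}
Admissible data are abundant. For fixed $\mathring g$ and $s$ near their background values, the map $(q,w)\mapsto(T(\mathbf n,\mathbf n),T(\mathbf n,\pa_i))$ is a local diffeomorphism near $0$. Hence the perturbation of $(\mathring g,\mathring K,s)$ can be any small element of $H^{N+2}\times H^{N+1}\times H^N$, and \eqref{constr} then determines $(q,w)\in H^N$ pointwise.
\end{remark}

\subsection{Related work and key points in the proof}

The linear stability theory of \eqref{FLRW} goes back to Lifshitz \cite{Lif}, and viscous damping of its sound waves was studied by Weinberg \cite{Wei}. Most nonlinear results require faster expansion. With a positive cosmological constant, FLRW solutions of the Einstein-Euler system are future stable \cite{RS,LV,Oli}. See \cite{Rin} for accelerated expansion driven by a scalar field, and \cite{AF} for the linearly expanding Milne model.

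Much less is known when the expansion is decelerated. Using Christodoulou's theorem \cite{Chr}, Speck \cite{Spe} showed that a perfect radiation fluid on the fixed background \eqref{FLRW} forms shocks from arbitrarily small data. Fluids with smaller sound speed on fixed decelerated backgrounds are treated in \cite{FMOOW}. For the coupled equations, the closest result is due to M.~Taylor \cite{Tay}. He proved that the metric \eqref{FLRW} is stable for the Einstein-massless Vlasov system under compactly supported, spherically symmetric perturbations. Bernhardt \cite{Ber} proved stability without symmetry for a scalar field with exponential potential, when the scale factor grows like a power of proper time greater than $2/3$. Table 1 compares these results. To our knowledge, Theorem \ref{thm.non} is the first nonlinear stability theorem without symmetry for the metric \eqref{FLRW}, with any matter model.

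\begin{table}[h]
\centering\small
\begin{tabular}{l|l|l|l}
\hline
Matter & Exponent & Setting & Result\\
\hline
scalar field \cite{Ber} & in $(2/3,1)$ & coupled, no symmetry & stable\\
perfect radiation \cite{Spe} & $1/2$ & fixed metric & shocks\\
massless Vlasov \cite{Tay} & $1/2$ & coupled, spherical symmetry & stable\\
viscous radiation (here) & $1/2$ & coupled, no symmetry & stable\\
\hline
\end{tabular}
\medskip
\caption{Decelerated models, with the growth exponent of the scale factor in proper time}
\end{table}

For viscous relativistic fluids, small global solutions on a fixed flat spacetime were obtained for other models in \cite{KNOR,Sro}. The local theory of the Einstein-Israel-Stewart system was developed in \cite{BDN} for bulk viscosity. With shear stress, causality and local solvability in Gevrey classes were studied in \cite{BDHNR}. We refer to \cite{Dis} for a survey.

Our method comes from Duan's work \cite{Duan} on the one-species Vlasov-Maxwell-Boltzmann system. There, a field with no dissipation of its own is coupled to the undamped moments of a degenerately dissipative medium. Duan adds two interactive time-frequency functionals to the natural energy. One acts within the moment system, in the spirit of \cite{UKS}, and the other pairs the field with the moments. We follow this plan with the Einstein equations in place of the Maxwell equations. Our functional $\CI$ in \eqref{def.I} is his first functional, with $s$ playing the role of the stress moment. Four further points are needed.

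The first point concerns the region $|k|t\gg1$ inside the horizon. The coupling has size $t^{-1}$, while at low frequency the viscosity acts only after time $|k|^{-2}$. The integral of the coupling over $|k|^{-1}\le t\le|k|^{-2}$ is therefore unbounded as $k\to0$. We design the field-fluid functional $\CJ$ in \eqref{def.J} to cancel this exchange of energy, whereas its counterpart in \cite{Duan} produces dissipation. It is a normal form, cf.~\cite{Sha}, and the required non-resonance is supplied by \eqref{causal}.

The second point concerns the region $|k|t\lesssim1$. There the evolution equations in \eqref{lin} have solutions growing like $t^{1/2}$ and $t$. These violate the gauge condition, and we remove them by adding multiples of that condition to the equations. This is the idea of constraint damping \cite{BFHR,Rin}. We apply it only in this region, because inside the horizon we need the unmodified wave operator.

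Third, the energy gives only $|\pa h|\le C\eps/t$, which just fails to be integrable. A Strichartz estimate on dyadic time intervals gains a factor $t^{-1/4}$ on average. For this reason neither spatial weights nor a null structure are needed.

Last, the nonlinear fluid equations are not given in symmetric form, and their double shear characteristics split when $\pi\ne0$. We construct a smooth symmetrizer from the residues of a symmetric block of the resolvent. This is related to the full symmetrizers of Friedrichs and Lax \cite{FL}.

\subsection{Notations}

Indices $a,b,c,d$ run from $0$ to $3$ with $x^0=t$, indices $i,j$ run from $1$ to $3$, and repeated indices are summed. The positive constants $C$ and $\la$ may change from line to line. They depend only on $t_0$, the order of regularity and the coefficients in \eqref{EIS}. We write $A\sim B$ if $\la A\le B\le CA$. Function spaces are over $\R^3_x$, and $\|\cdot\|$ and $(\cdot,\cdot)$ are the norm and the inner product of $L^2$. The derivative $\pa^\al$ is purely spatial. A hat denotes the Fourier transform in $x$, with $\pa_j$ corresponding to $ik_j$. The Hermitian product $(\cdot\mid\cdot)$ is linear in its first argument. For a $3\times3$ matrix, $\lag\cdot\rag$ is the symmetric trace-free part. The nine-dimensional space of values of $U$ carries the norm
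\begin{equation}\label{norm}
|U|^2=\frac34|q|^2+4|w|^2+\frac1{2\mu}|s|^2,
\end{equation}
and products and adjoints on this space refer to \eqref{norm}.

Section \ref{sec.red} contains the reduced equations and their local theory. Theorem \ref{thm.tf} and Corollary \ref{cor.lin} are proved in Section \ref{sec.lin}, and Theorems \ref{thm.non} and \ref{thm.asy} in Section \ref{sec.non}.

\section{Reduced equations}\label{sec.red}

\subsection{The fluid equations}

The last two equations of \eqref{EIS} are conformally invariant \cite{BRSSS}. Indeed, let
\[
g=\Omega^2\bar g,\qquad u^a=\Omega^{-1}\bar u^a,\qquad p=\Omega^{-4}\bar p,\qquad \pi_{ab}=\Omega^{-2}\bar\pi_{ab}.
\]
Then $T_{ab}=\Omega^{-2}\bar T_{ab}$, and $\na^aT_{ab}=\Omega^{-4}\bar\na^a\bar T_{ab}$ because $T$ is trace-free. With lower indices we have $\sigma=\Omega\bar\sigma$, $\omega=\Omega\bar\omega$, and
\begin{align*}
\na_cu^c&=\Omega^{-1}\big(\bar\na_c\bar u^c+3\bar u^c\pa_c\log\Omega\big),\\
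\lag u^c\na_c\pi\rag&=\Omega^{-3}\big(\lag\bar u^c\bar\na_c\bar\pi\rag-4(\bar u^c\pa_c\log\Omega)\bar\pi\big).
\end{align*}
So the derivatives of $\Omega$ cancel in \eqref{EIS}$_3$, and every remaining term has the factor $\Omega^{-2}$.

Take $\Omega=t$. Then $\bar p=1+q$, $\bar u_i=w_i$, and $s$ is the matrix of $\bar\pi$ in the frame $\bar e_i=te_i$. The components of the barred fluid equations in the frame $(\bar u,\bar e_i)$ are nine equations for $U$. Each is the sum of an expression linear in $(\pa U,\pa h)$ and an undifferentiated term which vanishes with $s$. All coefficients are smooth functions of $(h,U)$. To first order,
\[
\bar\na_c\bar u^c=\na_x\cdot w+\tr K,\qquad \bar\sigma=\lag\na_xw+K\rag,\qquad
\bar u^c\bar\na_c\bar u_i=\pa_tw_i-\tfrac12\pa_ih_{00}.
\]
This gives the left-hand sides of \eqref{lin}$_{2,3,4}$. In particular, the coefficient $\CA^0(h,U)$ of $\pa_tU$ is invertible near $0$. After multiplication by its inverse, the fluid equations become
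\begin{equation}\label{fluid}
\pa_tU+A^j(h,U)\pa_jU+\FL U=\FC\,\pa h+R_1(h,U)\pa h+R_2(h,U)s .
\end{equation}
Here $\FL U=[0,0,s/\tau_0]$, the matrix $\FC$ is constant, and $A^j,R_1,R_2$ are smooth with $R_1(0)=R_2(0)=0$. Put $A_0^j=A^j(0)$. Then \eqref{lin}$_{2,3,4}$ hold with
\begin{equation}\label{def.f}
f=-(A^j-A_0^j)\pa_jU+R_1\pa h+R_2s .
\end{equation}

The matrix $A_0(k)=A_0^jk_j$ is given by
\begin{equation}\label{A0}
A_0(k)U=\big[\tfrac43k\cdot w,\ \tfrac14(kq+sk),\ 2\mu\lag k\otimes w\rag\big].
\end{equation}
It is self-adjoint for \eqref{norm}, and so is $\FL$. By separating $w\perp k$ from $w\parallel k$, one finds that the eigenvalues of $A_0(k)$ are $\pm c_T|k|$ (double), $\pm c_L|k|$ (simple) and $0$ (triple). Note that $0<c_T<c_L<1$.

\subsection{The Einstein equations}

The conformal transformation law of the Ricci tensor gives
\[
\Ric[g]_{ab}=\Ric[\bar g]_{ab}+\frac2t\Gamma^0_{ab}+\frac1t\bar g_{ab}\Gamma^0
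+\frac1{t^2}\big(4\delta_a^0\delta_b^0-\bar g_{ab}\bar g^{00}\big).
\]
We also have the usual formula
\[
\Ric[\bar g]_{ab}=-\tfrac12\bar g^{cd}\pa_c\pa_dh_{ab}+\bar g_{c(a}\pa_{b)}\Gamma^c+Q_{ab}(\bar g)[\pa h,\pa h],
\]
where $Q$ is quadratic in $\pa h$. Let $\CG^a=\Gamma^a-\frac2t(\bar g^{0a}-m^{0a})$. The reduced Einstein equations are
\begin{equation}\label{red}
\Ric[g]_{ab}-T_{ab}=\bar g_{c(a}\pa_{b)}\CG^c+t^{-1}\bar g_{ab}\CG^0 .
\end{equation}
In other words, the contracted symbols $\Gamma^c$ in the two formulas above are replaced by the right-hand side of \eqref{gauge}. After this replacement, the linear parts of the various terms are
\begin{align*}
\bar g_{c(a}\pa_{b)}\Gamma^c:&\quad t^{-1}(\pa_ah_{0b}+\pa_bh_{0a})-t^{-2}(\delta_a^0h_{0b}+\delta_b^0h_{0a}),\\
2t^{-1}\Gamma^0_{ab}:&\quad -t^{-1}(\pa_ah_{0b}+\pa_bh_{0a}-\pa_th_{ab}),\\
t^{-1}\bar g_{ab}\Gamma^0:&\quad -2t^{-2}m_{ab}h_{00},\\
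-t^{-2}\bar g_{ab}\bar g^{00}:&\quad t^{-2}(h_{ab}+m_{ab}h_{00}).
\end{align*}
The gauge was chosen so that the derivatives of $h_{0a}$ in the first line cancel against the second line, as in \cite{Rin}. The linearization of \eqref{red} is therefore
\[
\Big(\pa_t^2+\frac2t\pa_t-\Delta_x\Big)h_{ab}
=\frac2{t^2}\big(\delta\bar T_{ab}-h_{ab}+m_{ab}h_{00}+\delta_a^0h_{0b}+\delta_b^0h_{0a}\big).
\]
Since $\bar u_0=-1+\frac12h_{00}$ to first order,
\[
\delta\bar T_{00}=3q-3h_{00},\qquad \delta\bar T_{0i}=h_{0i}-4w_i,\qquad \delta\bar T_{ij}=q\delta_{ij}+h_{ij}+s_{ij}.
\]
Thus the right-hand side is $t^{-2}(\FM h+\FB U)$, with $\FM$ and $\FB$ as in \eqref{MB}.

Apart from $\bar g^{cd}\pa_c\pa_dh$, every term of \eqref{red} is $t^{-2}$ times a smooth function of $(h,t\pa h,U)$, that is, of $Y$. Multiply \eqref{red} by $-2t/\bar g^{00}$ and use
\[
\pa_t^2H=t\pa_t^2h+2\pa_th,\qquad t\pa_j\pa_th=\pa_j\pa_tH-t^{-1}\pa_jH .
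\]
We obtain \eqref{lin}$_1$ with
\begin{equation}\label{def.F}
F=2\beta^j(h)\pa_j\pa_tH+\gamma^{ij}(h)\pa_i\pa_jH+t^{-1}\CN(Y).
\end{equation}
Here $\beta^j=-\bar g^{0j}/\bar g^{00}$ and $\gamma^{ij}=-\bar g^{ij}/\bar g^{00}-\delta^{ij}$ vanish at $h=0$. The function $\CN$ is smooth, has no explicit dependence on $t$, and vanishes to second order at $0$.

Similarly, $t\,m_{ac}\CG^c$ is a smooth function of $Y$ whose linear part is the left-hand side of \eqref{lin}$_5$. Hence \eqref{gauge} is the same as \eqref{lin}$_5$ with
\begin{equation}\label{def.r}
r=r(Y)\quad\text{smooth and vanishing to second order at }0 .
\end{equation}

\subsection{Hyperbolicity and local existence}

Write $A=A^j(h,U)k_j$.

\begin{lemma}\label{lem.sym}
For $(h,U)$ near $0$ and $k\ne0$ there is a positive self-adjoint matrix $\CS(h,U,k)$, smooth and homogeneous of degree zero in $k$, such that $\CS A$ is self-adjoint and $\CS(0,0,k)=I$.
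\end{lemma}

\begin{proof}
Take $|k|=1$. The spectrum of $A$ consists of five clusters, near $0$, $\pm c_T$ and $\pm c_L$. Their spectral projections are real and smooth, and they are orthogonal at $(h,U)=0$. It suffices to find, on each spectral subspace, a smooth inner product for which $A$ is symmetric and which agrees with \eqref{norm} at $(h,U)=0$. We then declare the five subspaces orthogonal. On the two one-dimensional subspaces we use \eqref{norm} itself.

For the other subspaces we compute the principal symbol. Freeze $\bar g$, and describe a variation $\delta U$ by $(\delta q,v,b)$. Here $v\in\R^3$ and the symmetric trace-free matrix $b$ are the components of $\delta\bar u$ and $\delta\bar\pi$ in the frame $\bar e_i$. This is a smooth linear change of variables, equal to the identity at $(h,U)=0$. The condition $\bar\pi\bar u=0$ gives
\[
\delta\bar\pi=b+\bar u\otimes sv+sv\otimes\bar u .
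\]
For the covector $\xi=(-z,k)$, put $d=\xi(\bar u)$ and $\nu_i=\xi(\bar e_i)$. Both are affine in $z$. After \eqref{EIS}$_3$ is divided by $\tau$, the three components of the principal symbol $\CA^0(A-z)\delta U$ are
\begin{equation}\label{symbol}
\begin{aligned}
&3d\,\delta q+4\bar p\,\nu\cdot v+\nu\cdot sv,\\
&d(4\bar p+s)v+\nu\,\delta q+b\nu,\\
&d\,b+2\mu\bar p\lag\nu\otimes v\rag+\tfrac43(\nu\cdot v)s
-\ell_2\big\lag s\lag\nu\otimes v\rag\big\rag-\tfrac12\ell_3\big\lag s(\nu\otimes v-v\otimes\nu)\big\rag .
\end{aligned}
\end{equation}

At the value of $z$ for which $d=0$, the kernel of \eqref{symbol} contains the three-dimensional space $\{v=0,\ \nu\,\delta q+b\nu=0\}$. So $A$ is a multiple of the identity on the subspace of the cluster near $0$, and \eqref{norm} can be used there too.

It remains to treat the clusters near $\pm c_T$. Set \eqref{symbol} equal to $(0,y,0)$ with $y\in\R^3$, and eliminate $\delta q$ and $b$. This gives $\FN v=d\,y$, where
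\[
\FN=n_1I+n_2s+n_3\,\nu\otimes\nu+n_4\,s\nu\otimes\nu+n_5\,\nu\otimes s\nu
\]
and the scalars $n_j$ are polynomials in $z$. Define $X_0\delta U=v$ and $Z_0y=(\CA^0)^{-1}(0,y,0)$. These maps do not depend on $z$, and
\[
X_0(z-A)^{-1}Z_0=-d\,\FN^{-1}.
\]
Let $z$ be real and near $2$, and let $y_0$ be the projection of $s\nu$ onto $\nu^\perp$. In the splitting $\nu^\perp\oplus\R\nu$,
\[
\FN=\begin{pmatrix}\FN_\perp&a_1y_0\\ a_2y_0^T&a_3\end{pmatrix},
\]
where $\FN_\perp$ is symmetric and $a_1,a_2,a_3$ are scalars with $a_3\neq0$. The upper left block of $\FN^{-1}$ is $(\FN_\perp-a_1a_2a_3^{-1}y_0y_0^T)^{-1}$, which is symmetric. Put
\[
P(z)=(\nu\cdot\nu)I-\nu\otimes\nu=\sum_{j=0}^2P_jz^j .
\]
It follows that the rational matrix function
\[
\Phi(z)=P(z)X_0(z-A)^{-1}Z_0P(z)
\]
is symmetric for real $z$ near $2$, and hence for all $z$.

Let $\Pi$ be the spectral projection of one of the two clusters, and put
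\[
X=\sum_{j}P_jX_0(A)^j\,\Pi,\qquad Z=\sum_j\Pi\,(A)^jZ_0P_j,
\]
where $(A)^j$ is the $j$th power of $A$. Integration around the cluster gives
\[
XZ=\frac1{2\pi i}\oint\Phi(z)\,dz,\qquad XAZ=\frac1{2\pi i}\oint z\Phi(z)\,dz .
\]
So both matrices are symmetric. At $(h,U)=0$ we have
\[
\Phi(z)=\frac{z}{4z^2-\mu}(I-k\otimes k),\qquad XZ=\frac18(I-k\otimes k).
\]
By continuity, $y\cdot XZy$ is positive definite on $k^\perp$ for $(h,U)$ near $0$. In particular, $Z$ maps $k^\perp$ isomorphically onto the range of $\Pi$. For $V$ in this range and $y\in k^\perp$, define
\[
(\!(V,Zy)\!)=y\cdot XV .
\]
This is a smooth inner product because $XZ$ is symmetric and positive on $k^\perp$. It makes $A$ symmetric because $XAZ$ is symmetric.

Finally, let $(h,U)=0$ and $V=Zy=[0,w,s]$. Then $w=XV=y/8$, so $(\!(V,V)\!)=8|w|^2$. By \eqref{A0}, $s=\pm2\mu c_T^{-1}\lag k\otimes w\rag$, whence $|s|^2=8\mu|w|^2$. Thus $|V|^2=8|w|^2$ as well, and the proof is complete.
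\end{proof}

We use the following standard theorem; see \cite[Chapter 7]{Met} or \cite[Section 5.2]{MET}. Consider a first-order quasilinear system on $\R^3$ with smooth coefficients, which has $0$ as a solution and has a smooth symmetrizer homogeneous of degree zero. For data in $H^N$ with $N>5/2$, it has a unique local solution in $C_tH^N$. The solution continues as long as its $H^N$ norm stays bounded and its values stay in a compact part of the domain of the symmetrizer.

\begin{lemma}\label{lem.loc}
For data as in Theorem \ref{thm.non}, the system \eqref{EIS}, \eqref{gauge} has a unique local solution with $h_{0a}(t_0)=0$ and $Y\in C_tH^N$. It satisfies $E_N(t_0)\le C\eps^2$, and it continues as long as $E_N$ stays below a fixed small constant.
\end{lemma}

\begin{proof}
At $t=t_0$ set
\[
h_{0a}=0,\qquad h_{ij}=t_0^{-2}\mathring g_{ij}-\delta_{ij},\qquad t_0\pa_th_{ij}=2(\mathring K_{ij}-\delta_{ij}-h_{ij}).
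\]
These values induce $\mathring g$ and $\mathring K$. The equations $\CG^a=0$ then form an invertible linear system for $\pa_th_{0a}$, and we solve it. This gives $E_N(t_0)\le C\eps^2$.

Write \eqref{red} and \eqref{fluid} as a first-order system for $(h,\pa h,U)$. Its principal part is block diagonal. The metric block is symmetric hyperbolic, and the fluid block is symmetrized by Lemma \ref{lem.sym}. So the quoted theorem applies.

The tensor $T$ is trace-free, and it is divergence-free by the fluid equations. The contracted Bianchi identity applied to \eqref{red} therefore gives a homogeneous linear system for $\CG$ with principal part $\bar g^{cd}\pa_c\pa_d\CG^a$. At $t=t_0$ we have $\CG=0$. By \eqref{constr}, the trace-reversed left-hand side of \eqref{red} vanishes there when contracted with $\mathbf n$, and this gives $\pa_t\CG=0$. Hence $\CG\equiv0$, so that \eqref{EIS} and \eqref{gauge} hold.
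\end{proof}

\section{Linear non-homogeneous system}\label{sec.lin}

\subsection{Dissipation of the fluid}

The fluid equations in \eqref{lin} can be written as
\begin{equation}\label{fluid.F}
\pa_t\hat U+\big(iA_0(k)+\FL\big)\hat U=\hat G,\qquad G=\FC\,\pa h+f .
\end{equation}
Since $t\pa_th=\pa_tH-h$ and $t\na_xh=\na_xH$,
\begin{equation}\label{G}
|\hat G|\le Ct^{-1}|\hat Y|+|\hat f| .
\end{equation}
For a constant $\kappa_1>0$, define
\begin{equation}\label{def.I}
\CI=\frac1{1+|k|^2}\re\Big\{\big(i\lag k\otimes\hat w\rag\mid\hat s\big)+\kappa_1\big(ik\hat q\mid\hat w\big)\Big\}.
\end{equation}

\begin{lemma}\label{lem.I}
If $\kappa_1$ is small enough, then $|\CI|\le C|\hat U|^2$ and
\begin{equation}\label{I}
\pa_t\CI+\la\rho|\hat U|^2\le C|\hat s|^2+\frac{C|\hat G|^2}{1+|k|^2}.
\end{equation}
If $\kappa_2>0$ is also small enough, then $\CE^{\rm fl}:=|\hat U|^2+\kappa_2\CI\sim|\hat U|^2$ and
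\begin{equation}\label{Efl}
\pa_t\CE^{\rm fl}+\la\big(|\hat s|^2+\rho|\hat U|^2\big)\le2\re(\hat G\mid\hat U)+C|\hat G|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\lag k\otimes\hat w\rag|^2=\frac12|k|^2|\hat w|^2+\frac16|k\cdot\hat w|^2$. Hence \eqref{fluid.F} and \eqref{A0} give
\begin{multline*}
\pa_t\re\big(i\lag k\otimes\hat w\rag\mid\hat s\big)+\mu|k|^2|\hat w|^2\\
\le C|k||\hat w||\hat s|+C|k|^2(|\hat q|+|\hat s|)|\hat s|+C|k||\hat G||\hat U|
\end{multline*}
and
\[
\pa_t\re(ik\hat q\mid\hat w)+\tfrac14|k|^2|\hat q|^2\le C|k|^2\big(|\hat w|^2+|\hat q||\hat s|\big)+C|k||\hat G||\hat U| .
\]
Add $\kappa_1$ times the second inequality to the first, with $C\kappa_1\le\mu/2$. Young's inequality and division by $1+|k|^2$ yield \eqref{I}. Then \eqref{Efl} follows from the identity
\[
\pa_t|\hat U|^2+(\mu\tau_0)^{-1}|\hat s|^2=2\re(\hat G\mid\hat U).\qedhere
\]
\end{proof}

\subsection{Time-frequency functional inside the horizon}

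\begin{lemma}\label{lem.in}
There are $R\ge1$ and a quadratic form $\CE^{\rm in}\sim|\hat Y|^2$, defined for $|k|t\ge R$, which satisfies \eqref{tf} in this region.
\end{lemma}

\begin{proof}
Let $W_\pm=\pa_t\hat H\pm i|k|\hat H$ and $|W|^2=|W_+|^2+|W_-|^2$. For $|k|t\ge1$,
\[
|\hat h|\le\frac{|W|}{|k|t},\qquad |\hat Y|^2\sim|W|^2+|\hat U|^2,\qquad \frac1{|k|t^2}\le4\varpi .
\]
In particular $t^{-1}|\hat h|\le C\varpi|\hat Y|$. Therefore
\begin{align}
\pa_tW_\pm&=\pm i|k|W_\pm+t^{-1}\FB\hat U+\hat F+O(\varpi|\hat Y|),\label{W}\\
\hat G&=t^{-1}\sum_\pm\FC_\pm W_\pm+\hat f+O(\varpi|\hat Y|),\label{GW}
\end{align}
where the matrices $\FC_\pm$ are bounded and depend only on $k/|k|$. Put $\Lambda_\pm=\FB+\FC_\pm^*$. Combine \eqref{Efl} with \eqref{G}, \eqref{W} and \eqref{GW}, and apply Young's inequality to $(\hat f\mid\hat U)$. This gives
\begin{multline}\label{in1}
\pa_t\big(\CE^{\rm fl}+|W|^2\big)+\la\big(|\hat s|^2+\rho|\hat U|^2\big)
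\le\frac2t\sum_\pm\re(\Lambda_\pm\hat U\mid W_\pm)\\
+C\varpi|\hat Y|^2+C|\hat F||\hat Y|+C\rho^{-1}|\hat f|^2 .
\end{multline}

To remove the first term on the right, consider $\Theta_\pm=iA_0(k)+\FL\pm i|k|$. Since $A_0(k)$ and $\FL$ are self-adjoint,
\[
|{\rm Im}\,(\Theta_\pm V\mid V)|\ge(1-c_L)|k||V|^2\qquad\text{for all }V .
\]
By \eqref{causal}, $\Theta_\pm$ is invertible and $|\Theta_\pm^{-1}|\le C/|k|$. Define
\begin{equation}\label{def.J}
\CJ=\frac2t\sum_\pm\re\big(\Lambda_\pm\Theta_\pm^{-1}\hat U\mid W_\pm\big),\qquad\text{so that}\quad |\CJ|\le\frac{C}{|k|t}|\hat Y|^2 .
\end{equation}
When $\CJ$ is differentiated, the term $-(iA_0+\FL)\hat U$ of $\pa_t\hat U$ and the term $\pm i|k|W_\pm$ of $\pa_tW_\pm$ together produce the factor $-\Theta_\pm$. Every other term retains the factor $(|k|t)^{-1}$. Thus
\[
\Big|\pa_t\CJ+\frac2t\sum_\pm\re(\Lambda_\pm\hat U\mid W_\pm)\Big|
\le\frac{C}{|k|t}\Big(\frac{|\hat Y|}t+\varpi|\hat Y|+|\hat F|+|\hat f|\Big)|\hat Y| .
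\]
Moreover,
\[
\frac{|\hat f||\hat Y|}{|k|t}\le t^{-2}|\hat Y|^2+|k|^{-2}|\hat f|^2\le\varpi|\hat Y|^2+\rho^{-1}|\hat f|^2 .
\]
Set $\CE^{\rm in}=\CE^{\rm fl}+|W|^2+\CJ$. By \eqref{def.J}, it is equivalent to $|\hat Y|^2$ for $|k|t\ge R$ if $R$ is large. Adding the estimate of $\pa_t\CJ$ to \eqref{in1} proves \eqref{tf}.
\end{proof}

\subsection{Time-frequency functional outside the horizon}

\begin{lemma}\label{lem.out}
Let $R$ be as in Lemma \ref{lem.in}. There is a quadratic form $\CE^{\rm out}\sim|\hat Y|^2$, defined for $|k|t\le2R$, which satisfies \eqref{tf} in this region.
\end{lemma}

\begin{proof}
In this proof a prime denotes $t\pa_t$. Put
\[
\phi=\hat h_{00},\qquad b=(\hat h_{0i}),\qquad \psi=\tfrac13\hat h_{ii},\qquad \chi=\lag(\hat h_{ij})\rag,
\]
and
\[
e=|\hat s|+|k|t|\hat Y|+t|\hat F|+t|\hat f|+|\hat r| .
\]
We write $\equiv$ for equality up to $O(e)$. Note that $t\pa_t^2\hat H=\hat h''+\hat h'$ and $t|k|^2|\hat H|\le|k|t|\hat Y|$. The first three lines of \eqref{lin} therefore give
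\begin{equation}\label{ode}
\begin{gathered}
\phi''+\phi'\equiv6(\hat q-\phi),\qquad \psi''+\psi'\equiv2(\hat q+\phi),\qquad \hat q'\equiv-2\psi',\\
b''+b'\equiv2b-8\hat w,\qquad \hat w'\equiv0,\qquad \chi''+\chi'\equiv0 .
\end{gathered}
\end{equation}
Introduce
\[
z_1=\phi'+3\psi'+4\phi,\qquad z_2=\hat q-\phi-\psi',\qquad z_3=b'+2b .
\]
From \eqref{ode} we compute
\[
z_1'\equiv3z_1+12z_2,\qquad z_2'\equiv-z_1-2z_2,\qquad z_3'\equiv z_3-8\hat w .
\]
These equations contain the growing modes mentioned in the introduction. However, the gauge condition \eqref{lin}$_5$ states that
\[
z_1\equiv0,\qquad z_3\equiv0 .
\]
We may therefore add any constant multiples of $z_1$ and $z_3$ to the right-hand sides. In this way we arrive at
\begin{equation}\label{neutral}
(\hat q+2\psi)'\equiv0,\qquad \hat w'\equiv0,\qquad (\chi+\chi')'\equiv0,
\end{equation}
and
\begin{equation}\label{stable}
\begin{gathered}
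z_2'\equiv-2z_2,\qquad z_1'\equiv-z_1+12z_2,\\
\hat q'\equiv-2\hat q+2\phi+2z_2,\qquad \phi'\equiv-3\hat q-\phi+3z_2,\\
b'\equiv-2b,\qquad (z_3+8\hat w)'\equiv-(z_3+8\hat w),\qquad (\chi')'\equiv-\chi' .
\end{gathered}
\end{equation}
The first quantity in \eqref{neutral} corresponds to the conserved curvature perturbation of cosmology \cite{BST}.

Set
\[
V_0=[\hat q+2\psi,\ \hat w,\ \chi+\chi'],\qquad V_1=[z_2,\ z_1,\ \hat q,\ \phi,\ b,\ z_3+8\hat w,\ \chi'].
\]
The map $(\hat h,\hat h',\hat q,\hat w)\mapsto(V_0,V_1)$ is a constant linear isomorphism. System \eqref{stable} has the form $V_1'\equiv M_1V_1$, where $M_1$ is a constant block triangular matrix. Its eigenvalues are $-1$, $-2$ and $(-3\pm i\sqrt{23})/2$. Hence
\[
Q_1(V)=\int_0^\infty|\exp(\theta M_1)V|^2\,d\theta
\]
is a positive definite quadratic form which decreases along the flow of $M_1$. Define
\[
\CE^{\rm out}=|V_0|^2+Q_1(V_1)+|\hat s|^2 .
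\]
Since $\pa_t\hat H=\hat h+\hat h'$ and $|k||\hat H|\le2R|\hat h|$, we have $\CE^{\rm out}\sim|\hat Y|^2$.

Equations \eqref{neutral}, \eqref{stable} and \eqref{lin}$_4$ imply
\begin{align*}
\pa_t\big(|V_0|^2+Q_1(V_1)\big)&\le Ct^{-1}e\,|\hat Y|,\\
\pa_t|\hat s|^2+2\tau_0^{-1}|\hat s|^2&\le C\big(t^{-1}|\hat Y|+|k||\hat Y|+|\hat f|\big)|\hat s| .
\end{align*}
Add these inequalities. Apply Young's inequality to $t^{-1}|\hat s||\hat Y|$, and use $|\hat f||\hat Y|\le|k||\hat Y|^2+|k|^{-1}|\hat f|^2$. The result is
\[
\pa_t\CE^{\rm out}+\tau_0^{-1}|\hat s|^2\le C(t^{-2}+|k|)|\hat Y|^2+C\big(|\hat F|+t^{-1}|\hat r|\big)|\hat Y|+C|k|^{-1}|\hat f|^2 .
\]
In the present region $\rho\le|k|\le C\varpi$, so \eqref{tf} follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm.tf}:}
Let $\zeta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,R]$ and equal to $0$ on $[2R,\infty)$. Define
\[
\CE=\zeta(|k|t)\,\CE^{\rm out}+\big(1-\zeta(|k|t)\big)\CE^{\rm in}.
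\]
Since $|\pa_t\zeta(|k|t)|\le C\varpi$, the theorem follows from Lemmas \ref{lem.in} and \ref{lem.out}. \qed

\medskip

\noindent{\bf Proof of Corollary \ref{cor.lin}:}
We may assume that the right-hand side of \eqref{lin.est} is finite. Then $\hat Y(\cdot,k)$ is absolutely continuous for almost every $k$. The time integral of $\varpi$ is bounded uniformly in $k$. Hence \eqref{tf}, Gronwall's inequality and Young's inequality give
\begin{multline}\label{pointwise}
\sup_{t_0\le t\le T}|\hat Y|^2+\int_{t_0}^T\big(|\hat s|^2+\rho|\hat U|^2\big)dt\\
\le C|\hat Y(t_0)|^2+C\Big(\int_{t_0}^T\big(|\hat F|+t^{-1}|\hat r|\big)dt\Big)^2+C\int_{t_0}^T\rho^{-1}|\hat f|^2dt .
\end{multline}
Multiply by $(1+|k|^2)^n$, integrate in $k$, and apply Minkowski's inequality to the middle term on the right. This proves \eqref{lin.est}. \qed

\section{Nonlinear system}\label{sec.non}

\subsection{A priori estimates and global existence}

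Let $Y\in C([t_0,T];H^N)$ be the solution given by Lemma \ref{lem.loc}. It solves \eqref{lin} with the sources \eqref{def.f}, \eqref{def.F} and \eqref{def.r}. Define
\begin{gather*}
\CL(t)=t^{-1}\big(\|H(t)\|_{L^\infty}+\|Y(t)\|_{L^\infty}\big),\\
\CX^2=\sup_{t_0\le t\le T}E_N+\int_{t_0}^T\CD_N\,dt+\Big(\int_{t_0}^T\CL\,dt\Big)^2 .
\end{gather*}
In Lemmas \ref{lem.low}--\ref{lem.str} we assume that $\CX$ is sufficiently small. No constant depends on $T$. From the definitions and the inequality $\|\varphi\|_{L^\infty}\le C\|\na_x\varphi\|_{H^1}$,
\begin{equation}\label{basic}
\|[h,\pa h]\|_{L^\infty}\le C\CL,\qquad \|\pa h\|_{H^N}\le Ct^{-1}E_N^{1/2},\qquad \|U\|_{L^\infty}\le C\CD_N^{1/2}.
\end{equation}

\begin{lemma}\label{lem.low}
We have
\begin{align}
\|F\|_{H^{N-1}}+t^{-1}\|r\|_{H^{N-1}}&\le C\CL E_N^{1/2},\label{est.F}\\
\|f\|_{H^{N-1}}+\|f\|_{\dot H^{-1}}&\le CE_N^{1/2}\big(\CD_N^{1/2}+t^{-1}E_N^{1/2}\big).\label{est.f}
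\end{align}
Consequently,
\begin{equation}\label{low}
\sup_{t_0\le t\le T}E_{N-1}+\int_{t_0}^T\CD_{N-1}\,dt\le C(\eps^2+\CX^4).
\end{equation}
\end{lemma}

\begin{proof}
Since $\CN$ and $r$ vanish to second order, Moser's inequalities give
\begin{equation}\label{quad}
t^{-1}\|[\CN(Y),r(Y)]\|_{H^N}\le Ct^{-1}\|Y\|_{L^\infty}\|Y\|_{H^N}\le C\CL E_N^{1/2}.
\end{equation}
Let $a(h)$ be one of the coefficients $\beta^j,\gamma^{ij}$, and let $|\al|\le N$. The commutator $[\pa^\al,a(h)]\na_x\pa H$ is a sum of products of a derivative of $\na_xa(h)$ and a derivative of $\pa H$, of total order $|\al|$. By Moser's inequalities and \eqref{basic},
\begin{equation}\label{comm}
\begin{aligned}
\|[\pa^\al,a(h)]\na_x\pa H\|&\le C\|\na_xh\|_{L^\infty}\|\pa H\|_{H^N}+C\|\na_xh\|_{H^N}\|\pa H\|_{L^\infty}\\
&\le C\CL E_N^{1/2}.
\end{aligned}
\end{equation}
For $|\al|\le N-1$ we also have $\|a(h)\pa^\al\na_x\pa H\|\le C\CL E_N^{1/2}$. This proves \eqref{est.F}.

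By \eqref{def.f}, $f$ is the product of $[\na_xU,s,\pa h]$ with a smooth function of $(h,U)$ which vanishes at $0$. Hence
\begin{align}
\|f\|_{H^{N-1}}&\le C\|\na_x[h,U]\|_{H^{N-2}}\big(\CD_N^{1/2}+t^{-1}E_N^{1/2}\big),\label{f.fine}\\
\|f\|_{L^{6/5}}&\le C\|[h,U]\|_{L^3}\big(\CD_N^{1/2}+t^{-1}E_N^{1/2}\big).\nonumber
\end{align}
Since $L^{6/5}\subset\dot H^{-1}$, we obtain \eqref{est.f}. Now \eqref{low} follows from Corollary \ref{cor.lin} with $n=N-1$.
\end{proof}

Lemma \ref{lem.low} loses one derivative. We recover it from the quasilinear structure.

\begin{lemma}\label{lem.top}
There is a functional $\CE^{\rm top}\sim\|\na_x^N[\pa H,U]\|^2$ such that
\begin{equation}\label{top}
\frac d{dt}\CE^{\rm top}+\la\CD_N\le C\CD_{N-1}+C(\CL+t^{-2})E_N .
\end{equation}
Consequently,
\begin{equation}\label{high}
\sup_{t_0\le t\le T}E_N+\int_{t_0}^T\CD_N\,dt\le C(\eps^2+\CX^4).
\end{equation}
\end{lemma}

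\begin{proof}
Let $|\al|=N$. The differentiated equations below are linear with Lipschitz coefficients and $L^2$ sources. The energy inequalities for them are understood in integrated form, and they are justified by Friedrichs mollification.

\emph{The metric.} Set
\[
\CE_\al=\|\pa_t\pa^\al H\|^2+\int_{\R^3}(\delta^{ij}+\gamma^{ij})\,\pa_i\pa^\al H\cdot\pa_j\pa^\al H\,dx .
\]
Apply $\pa^\al$ to \eqref{lin}$_1$, with $F$ given by \eqref{def.F}. Multiply by $\pa_t\pa^\al H$ and integrate by parts. The first derivatives of $\beta$ and $\gamma$ are bounded by $C\CL$. The commutators and the term $\CN$ are estimated by \eqref{comm} and \eqref{quad}. The linear source satisfies
\[
t^{-1}\|\pa^\al(\FM h+\FB U)\|\le Ct^{-2}E_N^{1/2}+Ct^{-1}\CD_N^{1/2}.
\]
Therefore
\begin{equation}\label{top1}
\frac d{dt}\CE_\al\le C(\CL+t^{-2})E_N+Ct^{-1}E_N^{1/2}\CD_N^{1/2}.
\end{equation}

\emph{The fluid.} Let $V=\pa^\al U$. By \eqref{fluid}, Moser's inequalities and \eqref{basic},
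\begin{equation}\label{V}
\|\pa_tV+A^j\pa_jV+\FL V\|\le Ct^{-1}E_N^{1/2}+CE_N^{1/2}\CD_N^{1/2}.
\end{equation}
We use the paradifferential calculus for symbols which are Lipschitz in $x$ and smooth and homogeneous in $k\ne0$ \cite[Chapters 5 and 6]{Met}. The operator $T_a$ has the order of $a$. The differences $T_aT_b-T_{ab}$ and $T_a^*-T_{a^*}$ are one order lower than $ab$ and $a$, respectively. If $a=a(x)$, then $(a-T_a)\pa_j$ is bounded on $L^2$. All these bounds are linear in each symbol, measured by the $W^{1,\infty}_x$ norms of finitely many $k$-derivatives on $|k|=1$.

With $\CS$ from Lemma \ref{lem.sym}, define the self-adjoint operator
\[
S=I+\tfrac12\big(T_{\CS-I}+T_{\CS-I}^*\big).
\]
The symbols $\CS-I$ and $A-A_0$ have size $O(E_N^{1/2})$ in the above sense. Also $\|\pa_t[h,U]\|_{L^\infty}\le CE_N^{1/2}$ by \eqref{fluid}. Hence $S-I$ and $\pa_tS$ have norm $O(E_N^{1/2})$ on $L^2$, and
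\[
SA^j\pa_j=A_0^j\pa_j+iT_{\CS A-A_0}+O_{L^2\to L^2}(E_N^{1/2}).
\]
The first operator on the right is skew-adjoint. The second is skew-adjoint up to $O(E_N^{1/2})$, since $\CS A-A_0$ is self-adjoint. Using \eqref{V} and $\|V\|^2\le C\CD_N$, we obtain
\begin{equation}\label{top2}
\frac d{dt}(SV,V)+\la\|\pa^\al s\|^2\le CE_N^{1/2}\CD_N+Ct^{-1}E_N^{1/2}\CD_N^{1/2}.
\end{equation}
Next, multiply \eqref{I} by $|k|^{2N}$ and integrate. By \eqref{G} and \eqref{est.f},
\begin{equation}\label{top3}
\frac d{dt}\int|k|^{2N}\CI\,dk+\la\int|k|^{2N}\rho|\hat U|^2dk\le C\|\na_x^Ns\|^2+Ct^{-2}E_N+CE_N\CD_N .
\end{equation}

\emph{Conclusion.} For a small $\kappa_3>0$, define
\[
\CE^{\rm top}=\sum_{|\al|=N}\big\{\CE_\al+(S\pa^\al U,\pa^\al U)\big\}+\kappa_3\int|k|^{2N}\CI\,dk .
\]
This functional has the stated equivalence. Observe that
\[
\CD_N\le C\|\na_x^Ns\|^2+C\int|k|^{2N}\rho|\hat U|^2dk+C\CD_{N-1}.
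\]
Add \eqref{top1}, \eqref{top2} and $\kappa_3\times$\eqref{top3}. Young's inequality and the smallness of $E_N$ give \eqref{top}.

Finally, $E_N\le C(\CE^{\rm top}+E_{N-1})$, because $\|\na_x^Nh\|\le Ct_0^{-1}\|\na_xH\|_{H^{N-1}}$. The time integral of $\CL+t^{-2}$ is at most $1+t_0^{-1}$. Thus \eqref{high} follows from \eqref{top}, \eqref{low} and Gronwall's inequality.
\end{proof}

\begin{lemma}\label{lem.str}
We have $\int_{t_0}^T\CL\,dt\le C(\eps+\CX^2)$.
\end{lemma}

\begin{proof}
We use the Strichartz estimate \cite{GV}
\[
\|e^{\pm it|\na_x|}\varphi\|_{L^4(\R;L^{12}(\R^3))}\le C\|\na_x\varphi\| .
\]
Combine it with Duhamel's formula and the embedding $W^{1,12}\subset L^\infty$. On any interval $J=[t_1,t_2]\subset[t_0,T]$ we get
\begin{equation}\label{str}
\|[H,\pa H]\|_{L^4(J;L^\infty)}\le C\|\pa H(t_1)\|_{H^2}+C\int_J\|\pa_t^2H-\Delta_xH\|_{H^2}\,dt .
\end{equation}
Take $J=J_n=[2^nt_0,2^{n+1}t_0]\cap[t_0,T]$ with $n\ge0$. Then $\int_{J_n}t^{-1}dt\le\log2$. By \eqref{lin}$_1$, \eqref{est.F} and \eqref{high}, the right-hand side of \eqref{str} is at most $C(\eps+\CX^2)$, uniformly in $n$. H\"older's inequality gives
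\[
\int_{J_n}t^{-1}\|[H,\pa H]\|_{L^\infty}\,dt\le C2^{-n/4}(\eps+\CX^2),
\]
which can be summed over $n$. The contribution of $h$ to $\CL$ is covered by $|h|\le t_0^{-1}|H|$. For $U$, we use \eqref{basic} and \eqref{high}:
\[
\int_{t_0}^Tt^{-1}\|U\|_{L^\infty}\,dt\le C\Big(\int_{t_0}^T\CD_N\,dt\Big)^{1/2}\le C(\eps+\CX^2).\qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm.non}:}
By Lemmas \ref{lem.top} and \ref{lem.str}, $\CX\le C(\eps+\CX^2)$ as long as $\CX$ is small. The quantity $\CX$ is continuous in $T$, and it is at most $C\eps$ when $T=t_0$. For small $\eps_0$, it follows that $\CX\le C\eps$ on the whole interval of existence. By Lemma \ref{lem.loc} the solution is global, and \eqref{non.est} follows from \eqref{basic}.

The metric $\bar g$ is uniformly close to $m$. Hence $|dx/dt|\le2$ along causal curves, and the slices $\{t={\rm const}\}$ are Cauchy hypersurfaces.

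Let $x^a(\theta)$ be a future directed causal geodesic with affine parameter $\theta$. Put $P_a=g_{ab}\,dx^b/d\theta$ and $\vec P=(P_1,P_2,P_3)$. There is a constant $c\ge0$ such that $\bar g^{ab}P_aP_b=-c^2t^2$. Thus $|P_0|\sim|\vec P|+ct$. The geodesic equations give
\[
\frac{dt}{d\theta}=t^{-2}\bar g^{0b}P_b\sim t^{-2}|P_0|,\qquad
\frac{dP_i}{d\theta}=-\frac1{2t^2}(\pa_i\bar g^{ab})P_aP_b .
\]
Therefore $|d\vec P/dt|\le C\|\na_xh\|_{L^\infty}(|\vec P|+ct)$. By \eqref{non.est} and Gronwall's inequality, $|\vec P|=O(t)$, and so $dt/d\theta$ is bounded. On any bounded forward interval of $\theta$, the pair $(x,P)$ thus remains in a compact set. Hence the geodesic is future complete. \qed

\subsection{Large-time behavior}

\noindent{\bf Proof of Theorem \ref{thm.asy}:}
The first bound in \eqref{rates} follows from \eqref{non.est}, \eqref{basic} and $\|h\|_{L^\infty}\le C\|\na_xh\|_{H^1}$. For the second bound, set
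\[
\CF(t)=\int_{\R^3}\rho\,(1+|k|^2)^{N-1}\CE^{\rm fl}\,dk\sim\|\na_xU\|_{H^{N-2}}^2 .
\]
By \eqref{Efl} and Young's inequality, $\pa_t\CE^{\rm fl}\le C\rho^{-1}|\hat G|^2$. Using \eqref{G}, \eqref{f.fine} and $\CD_N\le CE_N\le C\eps^2$, we find
\[
\frac{d\CF}{dt}\le C\|G\|_{H^{N-1}}^2\le C\eps^2t^{-2}+C\CD_N\CF .
\]
Let $t\ge2t_0$. Since $\CF\le C\CD_N$, estimate \eqref{non.est} provides $t_1\in[t/2,t]$ with $\CF(t_1)\le C\eps^2/t$. Gronwall's inequality on $[t_1,t]$ gives $\CF(t)\le C\eps^2/t$. For $t\le2t_0$ this bound is contained in \eqref{non.est}. As $\|U\|_{L^\infty}\le C\|\na_xU\|_{H^1}$, we have proved \eqref{rates}.

To prove \eqref{scat}, let $Y^*(k)=\sup_{t\ge t_0}|\hat Y(t,k)|$. Corollary \ref{cor.lin} and Lemma \ref{lem.low} show that
\begin{equation}\label{dom}
\int_{\R^3}(1+|k|^2)^{N-1}Y^*(k)^2\,dk\le C\eps^2 .
\end{equation}
By \eqref{est.F}, \eqref{est.f} and \eqref{pointwise}, for almost every $k$ we have
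\[
Y^*(k)<\infty,\qquad \hat F(\cdot,k)\in L^1(t_0,\infty),\qquad \hat U(\cdot,k),\ \hat f(\cdot,k)\in L^2(t_0,\infty).
\]
Fix such a $k\ne0$. By \eqref{fluid.F} and \eqref{G}, $\pa_t\hat U$ is also square integrable in time, so $\hat U(t,k)\to0$. Next, $|\hat h|\le Y^*/(|k|t)\to0$. Finally, \eqref{W} gives, for large $t$,
\[
\big|\pa_t\big(e^{\mp i|k|t}W_\pm\big)\big|\le Ct^{-1}|\hat U|+|\hat F|+C\varpi Y^*,
\]
and the right-hand side is integrable in time. Hence $e^{\mp i|k|t}W_\pm$ has a limit $W_\pm^\infty(k)$.

By \eqref{dom} and dominated convergence, all these limits hold in $L^2((1+|k|^2)^{N-1}dk)$. Define the free wave $H^+$ by
\[
(\pa_t\pm i|k|)\hat H^+=e^{\pm i|k|t}W_\pm^\infty .
\]
Then $\|\pa H^+\|_{H^{N-1}}\le C\eps$, and \eqref{scat} holds. \qed

\medskip

We close with the limits of the argument. The proof uses $\eta_0>0$ in an essential way, and in view of \cite{Spe} we do not expect Theorem \ref{thm.non} to hold for a perfect fluid. Dispersion on $\R^3$ enters through Lemma \ref{lem.str}, so toroidal slices are not covered. The metric perturbation is assumed to be square integrable, which excludes tails of size $|x|^{-1}$. Finally, the functional $\CJ$ relies on the gap between the fluid speeds and the speed of light. Massless particles have no such gap, so the Einstein-Boltzmann and Einstein-Vlasov systems near \eqref{FLRW} would require a further argument.

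\end{document}
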